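\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bG}{\mathbf G}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sp}{\operatorname{Sp}}

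\begin{document}

\title{Rigidity results for von Neumann algebras of lattices with infinite center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the infinite center version of Connes' rigidity problem for lattices in simple Lie groups. Specifically, let $G$ be a lattice in a connected simple Lie group of real rank at least two, with no restriction on the center. We determine all groups $H$ with $\cL(H)\cong\cL(G)$. There are finitely many, and each agrees with $G$ up to finite index and finite central subgroups. Perfect lattices in simply connected groups are W$^*$-superrigid, which covers Deligne's groups $\widetilde{\Sp}_{2n}(\Z)$, $n\geq 3$. Moreover, every lattice with torsion free center is recoverable from its reduced C$^*$-algebra, while some are not recoverable from their von Neumann algebra. The proofs use as an input a recent rigidity theorem for twisted factors of center-free lattices \cite{OAI26}.
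\end{abstract}

\maketitle

\section{Introduction}

The von Neumann algebra $\cL(G)$ of a countable group $G$, introduced by Murray and von Neumann \cite{MvN43}, is generated by the left regular representation of $G$. It is a II$_1$ factor exactly when $G$ is ICC. The group is called \emph{W$^*$-superrigid} if $\cL(G)\cong\cL(H)$ forces $G\cong H$ for every group $H$. Infinite amenable groups tend to be very far from this: for instance, the ICC ones all give the same factor \cite{Co76}.

Connes discovered that property (T) leads to the opposite behavior \cite{Co80}, and he conjectured that ICC property (T) groups are determined by their factors \cite{Co82}. The first W$^*$-superrigid groups were found in \cite{IPV13}, and the first ones with property (T) in \cite{CIOS23}. The general conjecture has since been disproved, see \cite{Zh26}. However, it holds in the case that motivated it: the preprint \cite{OAI26} establishes W$^*$-superrigidity of ICC property (T) lattices, even in the presence of $2$-cocycles and amplifications.

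All of this concerns factors. Groups with infinite center entered the subject with the work of Chifan, Fern\'andez Quero and Tan \cite{CFQT24}. Their idea is to disintegrate $\cL(G)\cong\cL(H)$ over the center, to recognize the fibers on the side of the unknown group $H$ as amplifications of twisted group factors, and then to rebuild $H$ from a rigidity theorem for the fibers. W$^*$-superrigid groups with infinite center were subsequently constructed by Donvil and Vaes \cite{DV24b} and by Chifan, Fern\'andez Quero, Osin and Tan \cite{CFQOT25}. The latter paper proposes a version of Connes' conjecture for property (T) groups with infinite center. In these works the central quotient is a wreath or wreath-like product, chosen so that deformation/rigidity theory applies to it.

The classical property (T) groups with infinite center are of a different kind. A simple Lie group with property (T) and infinite center covers the isometry group of a Hermitian symmetric space of rank at least two, and its lattices inherit both features \cite[Section 3.5]{BHV08}. The best known example is the preimage $\widetilde{\Sp}_{2n}(\Z)$ of $\Sp_{2n}(\Z)$ in the universal cover of $\Sp_{2n}(\R)$, which Deligne showed is not residually finite for $n\geq2$ \cite{De78}. To our knowledge, the rigidity problem has remained open for every such lattice. In this paper we solve it for all of them.

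\subsection{Statements of the main results}

Throughout, $\bG$ is a connected Lie group with simple Lie algebra, of real rank at least two. Its center may be infinite. We write $Z(H)$ for the center of a group $H$.

\begin{thmA}
Let $G<\bG$ be any lattice. Let $H$ be an arbitrary group and let $\Theta:\cL(H)\to\cL(G)$ be any $\ast$-isomorphism.
\begin{enumerate}
\item We have $H/Z(H)\cong G/Z(G)$. The subgroups $[G,G]<G$ and $[H,H]<H$ have finite index, and they become isomorphic after dividing by finite central subgroups. For a given $G$, there are only finitely many such groups $H$ up to isomorphism.
\item Assume that $\bG$ is simply connected and $G$ is perfect. Then $H\cong G$. Moreover, there are projections $p_1,\dots,p_r\in\cL(Z(G))$ with sum $1$, group isomorphisms $\delta_i:H\to G$ and a unitary $w\in\cL(G)$ such that
\[
\Theta(v_h)=w\Big(\sum_{i=1}^r p_i\,u_{\delta_i(h)}\Big)w^*,\quad\text{for all }h\in H.
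\]
\end{enumerate}
Here $(u_g)_{g\in G}$ and $(v_h)_{h\in H}$ are the canonical unitaries. In particular, $\widetilde{\Sp}_{2n}(\Z)$ is W$^*$-superrigid for all $n\geq3$.
\end{thmA}

The finite ambiguity in (1) does occur, and it can be described exactly. Put $\Gamma=G/Z(G)$. If $H$ is a central extension of $\Gamma$, every character of $Z(H)$ pushes the extension class forward to a scalar class. This gives a homomorphism
\[
\omega_H:\widehat{Z(H)}\to H^2(\Gamma,\T).
\]
Let $K_H$ be its image and let $m_H\in\mathbb N\cup\{\infty\}$ be the order of its kernel. The finite group $\Out(\Gamma)$ acts on $H^2(\Gamma,\T)$, and we define the \emph{multiplicity function}
\begin{equation}\label{mult}
n_H(x)=m_H\cdot\big|\{o\in\Out(\Gamma):o\cdot x\in K_H\}\big|,\qquad x\in H^2(\Gamma,\T),
\end{equation}
with $\infty\cdot0=0$. It does not depend on how $H/Z(H)$ is identified with $\Gamma$.

\begin{thmB}
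Let $G<\bG$ be any lattice and let $H$ be an arbitrary group. Then $\cL(G)\cong\cL(H)$ if and only if $H$ is countable, $H/Z(H)\cong G/Z(G)$ and $n_H=n_G$.
\end{thmB}

Both theorems come from a general result which transfers rigidity from a group to its central extensions. Its two hypotheses are recalled in Definitions \ref{defpp} and \ref{defts}.

\begin{thmC}
Let $\Gamma$ be a finitely generated ICC group which is properly proximal and twisted W$^*$-superrigid. Let $G$ be any countable central extension of $\Gamma$ and let $H$ be an arbitrary group. Then $\cL(G)\cong\cL(H)$ if and only if $H$ is a countable central extension of $\Gamma$ and there is an isomorphism of measure spaces $f:\widehat{Z(G)}\to\widehat{Z(H)}$, preserving the Haar measure classes, such that
\begin{equation}\label{fcond}
\omega_H(f(\chi))\in\Aut(\Gamma)\cdot\omega_G(\chi),\quad\text{for almost every }\chi.
\end{equation}
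\end{thmC}

The main point is to show that the FC-center of $H$, that is, the subgroup $H^{fc}$ of elements with finite conjugacy class, is central. Only then is $H$ a central extension of an ICC group. In \cite{CFQT24} the FC-center is located through a hyperbolic quotient of $\Gamma$, and a higher rank lattice has no infinite hyperbolic quotient. Instead, we work in a single fiber and prove that \emph{every} generating group of unitaries has a finite dimensional compact part (Proposition \ref{compact}). The argument adapts the boundary method of Ozawa and Popa \cite{OP10} in the form given by Boutonnet, Ioana and Peterson \cite{BIP21}. Reading the extension off the cocycles of the fibers follows \cite{CFQT24,DV24b,CFQOT25}.

We emphasize that the twisted W$^*$-superrigidity of center-free lattices is not proved here. It is quoted from the preprint \cite{OAI26} as Theorem \ref{oai}. Theorems A and B and Corollary D depend on it, while Theorem C does not.

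Our results also apply to reduced C$^*$-algebras. A group is \emph{C$^*$-superrigid} if it is determined among all groups by $C^*_r(G)$. Torsion free abelian groups \cite{Sc74} and finitely generated torsion free $2$-step nilpotent groups \cite{ER18} have this property, but not all torsion free groups do \cite{CHS26}. Non-amenable groups which are C$^*$-superrigid and not W$^*$-superrigid were constructed in \cite{CFQT24,AMCFQ26}. We show that this already happens for congruence subgroups.

\begin{corD}
Let $G<\bG$ be any lattice and let $H$ be an arbitrary group with $C^*_r(G)\cong C^*_r(H)$. Then $\cL(G)\cong\cL(H)$. If $Z(G)$ is torsion free, or if $G$ is as in Theorem A(2), then $G\cong H$.

Moreover, for $n\geq2$, the preimage in $\widetilde{\Sp}_{2n}(\Z)$ of the principal congruence subgroup of level $4$ is C$^*$-superrigid and is not W$^*$-superrigid.
\end{corD}

No isomorphism in these statements is assumed to preserve the canonical traces.

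\subsection{Organization of the article}

Section 2 collects facts on central extensions and twisted group factors. In Section 3 we prove the finiteness result for compact parts. Section 4 contains the analysis of the fibers and the proof of Theorem C. In Section 5 we recall what is needed about lattices. Theorem B is proved in Section 6, and Theorem A and Corollary D in Section 7.

\section{Central extensions and twisted group factors}

\subsection{Central extensions}

Let $\Gamma$ be an ICC group and let $1\to Z\to G\to\Gamma\to1$ be a countable central extension. Then $Z=Z(G)=G^{fc}$. Fix a section $s:\Gamma\to G$ with $s(1)=1$ and write $s(g)s(h)=c(g,h)s(gh)$. The universal coefficient theorem gives an exact sequence
\begin{equation}\label{uct}
0\to\Ext(\Gamma^{ab},Z)\to H^2(\Gamma,Z)\to\operatorname{Hom}(H_2(\Gamma),Z)\to0.
\end{equation}
Denote by $\epsilon_G:H_2(\Gamma)\to Z$ the image of $[c]$. By the five-term exact sequence in homology, the range of $\epsilon_G$ is $Z\cap[G,G]$; see \cite{Br82} for both facts.

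The group $H^2(\Gamma,\T)$ is the Pontryagin dual of $H_2(\Gamma)$, and $\omega_G(\chi)=[\chi\circ c]=\chi\circ\epsilon_G$. Thus $\omega_G$ is continuous and
\begin{equation}\label{dual}
K_G=(\ker\epsilon_G)^\perp,\qquad m_G=[Z:Z\cap[G,G]].
\end{equation}

\subsection{Integral decomposition}

For a normalized $2$-cocycle $\mu:\Gamma\times\Gamma\to\T$, the twisted group factor $\cL_\mu(\Gamma)$ acts on $\ell^2\Gamma$. It is generated by unitaries with $u_gu_h=\mu(g,h)u_{gh}$ and $\tau(u_g)=\delta_{g,1}$. For $\chi\in\widehat Z$ put
\[
\cM_\chi=\cL_{\chi\circ c}(\Gamma),\qquad \pi_\chi(zs(g))=\chi(z)u_g,\qquad\tau_\chi=\tau\circ\pi_\chi .
\]
The trace $\tau_\chi$ is $\chi$ extended by zero outside $Z$. If $\nu$ is a Borel probability measure on $\widehat Z$, the GNS representation of $\tau_\nu=\int\tau_\chi\,d\nu(\chi)$ generates
\[
\cM(G,\nu)=\int^\oplus_{\widehat Z}\cM_\chi\,d\nu(\chi).
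\]
This algebra has center $L^\infty(\widehat Z,\nu)$ and depends only on the class of $\nu$. For the Haar measure it is $\cL(G)$.

The next lemma is a form of \cite[Proposition 2.6]{CFQT24}.

\begin{lem}\label{corner}
Let $\cM$ be a separable II$_1$ factor, let $N\lhd H$ be groups and let $\rho:H\to\mathscr U(\cM)$ be a homomorphism. Assume that $\rho(H)''=\cM$, that $\tau(\rho(h))=0$ for all $h\notin N$, and that $\cD=\rho(N)''$ is finite dimensional. Let $e\in\cD$ be a minimal projection.

Then $\tau(e)^{-1}$ is an integer, and $e\cM e\cong\cL_\eta(\Lambda)$ for a finite index subgroup $\Lambda\leqslant H/N$ and a $2$-cocycle $\eta$. If $e=1$, then $\Lambda=H/N$ and the canonical unitary associated with $hN$ is a scalar multiple of $\rho(h)$.
\end{lem}

\begin{proof}
Since $\cM$ is a factor, $H$ permutes the minimal central projections of $\cD$ transitively. Hence all minimal projections of $\cD$ have the same trace, and $\tau(e)^{-1}$ is an integer. Let $z$ be the central support of $e$ in $\cD$. Its stabilizer $H_z$ has finite index in $H$ and contains $N$. Put $\Lambda=H_z/N$.

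The assumption on the trace gives $L^2(\cM)=\bigoplus_{hN\in H/N}\cD\rho(h)$. We have $e\cD\rho(h)e=e\cD e_h\rho(h)$, where $e_h=\rho(h)e\rho(h)^*$ is minimal in $\cD$. This space is zero if $h\notin H_z$. If $h\in H_z$, it is spanned by a unitary $w_{hN}$ of $e\cM e$. So $(w_\lambda)_{\lambda\in\Lambda}$ is an orthonormal basis of $L^2(e\cM e)$ with $w_\lambda w_{\lambda'}\in\T w_{\lambda\lambda'}$. The conclusion follows.
\end{proof}

\begin{lem}\label{line}
Let $\Gamma$ be ICC, let $\alpha,\beta\in\Aut(\Gamma)$, let $\xi:\Gamma\to\T$ be a map and let $w\in\cL_\mu(\Gamma)$ be a unitary. Define unitaries on $L^2(\cL_\mu(\Gamma))$ by
\[
\Pi(g)\zeta=\xi(g)\,wu_{\alpha(g)}w^*\,\zeta\,u_{\beta(g)}^*.
\]
If $\alpha\neq\beta$ in $\Out(\Gamma)$, there is no nonzero finite dimensional $\Pi$-invariant subspace. If $\alpha=\Ad(k)\circ\beta$, the only one is $\C wu_k$.
\end{lem}

\begin{proof}
The operator $\Pi(g)$ permutes the lines $\C wu_k$ according to $k\mapsto\alpha(g)k\beta(g)^{-1}$. If $p$ is an invariant projection of finite rank, then $k\mapsto\|p(wu_k)\|_2^2$ is invariant and summable. So it is supported on finite orbits.

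Suppose $k$ has a finite orbit. Then $\alpha$ and $\alpha'=\Ad(k)\circ\beta$ agree on a finite index normal subgroup $\Gamma_0$. For every $g\in\Gamma$, the element $\alpha'(g)^{-1}\alpha(g)$ centralizes $\alpha(\Gamma_0)$, so it is trivial by the ICC condition. Thus $\alpha=\Ad(k)\circ\beta$. As $\Gamma$ has trivial center, at most one $k$ satisfies this.
\end{proof}

\section{Compact parts in twisted group factors}

We use the following characterization of proper proximality \cite[Theorem 4.3]{BIP21} as a definition.

\begin{defn}\label{defpp}
A countable group $\Gamma$ is \emph{properly proximal} if the algebra of right translation invariant elements of $(\ell^\infty\Gamma/c_0\Gamma)^{**}$ has no left translation invariant state.
\end{defn}

\begin{prop}\label{compact}
Let $\Gamma$ be an ICC properly proximal group and let $\cM=\cL_\mu(\Gamma)$ for any $2$-cocycle $\mu$. Let $\mathcal G\leqslant\mathscr U(\cM)$ be any subgroup with $\mathcal G''=\cM$. Then the finite dimensional $\Ad(\mathcal G)$-invariant subspaces of $L^2(\cM)$ span a finite dimensional space.
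\end{prop}

\begin{proof}
Identify $L^2(\cM)=\ell^2\Gamma$ and let $J$ be the canonical conjugation. Assume by contradiction that there are finite dimensional invariant subspaces $E_n$ with $\dim E_n\to\infty$. Let $q_n$ be the projection onto $E_n$ and define states on $\mathbb B(\ell^2\Gamma)$ by
\[
\varphi_n(T)=\frac{\operatorname{Tr}(q_nT)}{\dim E_n}.
\]
Each $\varphi_n$ is invariant under $\Ad(vJvJ)$, for all $v\in\mathcal G$. Its restriction to $\cM$ is thus a normal $\Ad(\mathcal G)$-invariant state. The density of this state commutes with $\mathcal G''=\cM$, so the restriction is the trace. The same holds on $J\cM J$.

Let $\varphi$ be a weak$^*$ cluster point of $(\varphi_n)$. It has the same invariance and the same restrictions to $\cM$ and $J\cM J$, and it vanishes on compact operators. Let $(\pi,\mathcal H,\zeta)$ be its GNS triple. Consider the von Neumann algebra
\[
\mathcal S=\pi(\mathbb B(\ell^2\Gamma))''\cap\{\pi(Ju_gJ):g\in\Gamma\}',
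\]
which contains $\pi(\cM)$, and its state $\psi(T)=\langle T\zeta,\zeta\rangle$.

\begin{claim}\label{central}
We have $\psi(\pi(x)T)=\psi(T\pi(x))$ for all $x\in\cM$ and $T\in\mathcal S$.
\end{claim}

\begin{proof}[Proof of Claim \ref{central}]
Fix $v\in\mathcal G$ and $T\in\mathcal S$, and put $\zeta_v=\pi(v^*)\zeta$. Then $\|\pi(JyJ)\zeta_v\|=\|y\|_2$ for all $y\in\cM$. By Kaplansky's density theorem, there are contractions $a_k$ in the linear span of the $u_g$ with $\|a_k-v^*\|_2\to0$. Then also $\|a_k^*a_k-1\|_2\to0$.

The invariance of $\varphi$ extends to $\pi(\mathbb B(\ell^2\Gamma))''$ by weak continuity. Since $T$ commutes with $\pi(Ja_kJ)$, we get
\begin{align*}
\psi(T)&=\langle T\pi(Jv^*J)\zeta_v,\pi(Jv^*J)\zeta_v\rangle
=\lim_k\langle T\pi(Ja_kJ)\zeta_v,\pi(Ja_kJ)\zeta_v\rangle\\
&=\lim_k\langle T\zeta_v,\pi(Ja_k^*a_kJ)\zeta_v\rangle
=\langle T\zeta_v,\zeta_v\rangle=\psi(\pi(v)T\pi(v)^*).
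\end{align*}
Replacing $T$ by $T\pi(v)$ proves the claim for $x\in\mathcal G$. Both sides of the claimed identity are bounded by $\|T\|\|x\|_2$, and the span of $\mathcal G$ is $\|\cdot\|_2$-dense in $\cM$. So it holds for all $x$.
\end{proof}

The compact operators form an ideal on which $\varphi$ vanishes, so $\pi$ annihilates them. Hence $\pi|_{\ell^\infty\Gamma}$ induces a normal unital $\ast$-homomorphism
\[
\widetilde\pi:(\ell^\infty\Gamma/c_0\Gamma)^{**}\to\pi(\mathbb B(\ell^2\Gamma))''.
\]
Conjugation by $u_g$ and by $Ju_gJ$ implements left and right translation on $\ell^\infty\Gamma$. By normality, $\pi(u_g)$ and $\pi(Ju_gJ)$ implement the corresponding translations on the range of $\widetilde\pi$. Therefore $\widetilde\pi$ maps right invariant elements into $\mathcal S$. By Claim \ref{central}, $\psi\circ\widetilde\pi$ is a left invariant state on them. This contradicts proper proximality.
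\end{proof}

\section{Proof of Theorem C}

The following property is of the type introduced in \cite{DV24a}.

\begin{defn}\label{defts}
A countable ICC group $\Gamma$ is \emph{twisted W$^*$-superrigid} if the following holds. Let $\Lambda$ be any countably infinite ICC group, let $\mu$ and $\eta$ be $2$-cocycles on $\Gamma$ and $\Lambda$, and let $e\in\cL_\mu(\Gamma)$ be a nonzero projection. If $\Phi:\cL_\eta(\Lambda)\to e\cL_\mu(\Gamma)e$ is a $\ast$-isomorphism, then $e=1$, and there are a group isomorphism $\delta:\Lambda\to\Gamma$, a map $\xi:\Lambda\to\T$ and a unitary $w$ such that $\Phi(v_\lambda)=\xi(\lambda)wu_{\delta(\lambda)}w^*$ for all $\lambda\in\Lambda$.
\end{defn}

In this section, $\Gamma$ and $G$ are as in Theorem C and $Z=Z(G)$. We first treat one fiber.

\begin{prop}\label{fiber}
Let $\cM=\cL_\mu(\Gamma)$, let $H$ be a countable group and let $\rho:H\to\mathscr U(\cM)$ be a homomorphism. Assume that $\rho(H)''=\cM$ and that $\tau(\rho(h))=0$ for all $h\notin H^{fc}$. Then there are a surjective homomorphism $\delta:H\to\Gamma$ with kernel $H^{fc}$, a map $\xi:H\to\T$ and a unitary $w\in\cM$ such that
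\[
\rho(h)=\xi(h)\,wu_{\delta(h)}w^*,\quad\text{for all }h\in H.
\]
\end{prop}

\begin{proof}
The image under $\rho$ of a finite conjugacy class spans a finite dimensional $\Ad(\rho(H))$-invariant space. By Proposition \ref{compact}, $\rho(H^{fc})''$ is finite dimensional. Let $e$ be a minimal projection in it. Lemma \ref{corner} gives $e\cM e=\cL_\eta(\Lambda)$ with $\Lambda\leqslant H/H^{fc}$ of finite index, and $\cM\cong\mathbb M_k(\C)\otimes\cL_\eta(\Lambda)$ with $k=\tau(e)^{-1}$. Denote by $(w_\lambda)$ the canonical unitaries of $\cL_\eta(\Lambda)$.

The group $\Lambda$ is not yet known to be ICC, so we repeat the argument. Apply Proposition \ref{compact} to the group generated by $\mathscr U(\mathbb M_k(\C))\otimes1$ and the $1\otimes w_\lambda$. The orthonormal vectors $1\otimes w_\lambda$, $\lambda\in\Lambda^{fc}$, lie in finite dimensional invariant subspaces. Hence $\Lambda^{fc}$ is finite. It follows that $\Lambda/\Lambda^{fc}$ is an infinite ICC group, and so are its finite index subgroups.

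Now apply Lemma \ref{corner} to the factor $e\cM e$, the group $\{zw_\lambda:z\in\T,\lambda\in\Lambda\}$ and its normal subgroup $\{zw_\lambda:z\in\T,\lambda\in\Lambda^{fc}\}$. For a minimal projection $e'\leq e$ of $\operatorname{span}\{w_\lambda:\lambda\in\Lambda^{fc}\}$, the corner $e'\cM e'$ is a twisted factor of an infinite ICC group. Twisted W$^*$-superrigidity forces $e'=1$.

Thus $e=1$ and $\Lambda^{fc}$ is trivial. By the last assertion of Lemma \ref{corner}, $\cM$ is a twisted factor of the ICC group $H/H^{fc}$, whose canonical unitaries are scalar multiples of the $\rho(h)$. Applying Definition \ref{defts} to this identification finishes the proof.
\end{proof}

We allow an arbitrary measure in the next statement, in view of Corollary D.

\begin{prop}\label{global}
Let $\nu$ be a Borel probability measure on $\widehat Z$, let $H$ be a group and let $\Theta:\cL(H)\to\cM(G,\nu)$ be a $\ast$-isomorphism. Write $\Theta(v_h)=\int^\oplus\rho_\chi(h)\,d\nu(\chi)$. Then $H$ is countable, and $\rho_\chi$ satisfies the hypotheses of Proposition \ref{fiber} for almost every $\chi$. Moreover, $H^{fc}=Z(H)$ and $H/Z(H)\cong\Gamma$.
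\end{prop}

\begin{proof}
The group $H$ is countable because $\cM(G,\nu)$ has separable predual. Hence, outside a null set, $\rho_\chi$ is a unitary representation of $H$ which generates $\cM_\chi$.

The center-valued trace of $\cL(H)$ vanishes on $v_h$ when $h$ has an infinite conjugacy class. It is preserved by $\Theta$, and on $\cM(G,\nu)$ it is computed fiberwise. So, outside a null set, $\tau(\rho_\chi(h))=0$ for all $h\notin H^{fc}$.

By Proposition \ref{fiber}, $H/H^{fc}\cong\Gamma$ and $\rho_\chi(H^{fc})\subset\T$ for almost every $\chi$. Thus $\Theta(v_h)$ is central for every $h\in H^{fc}$, which means that $H^{fc}=Z(H)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem C}]
Let $\nu$ be the Haar measure of $\widehat Z$. Whenever $H$ is a central extension of $\Gamma$, we write $Z'=Z(H)$ and fix a section $s':\Gamma\to H$ with cocycle $c'$.

Assume that $\Theta:\cL(H)\to\cL(G)$ is a $\ast$-isomorphism. By Proposition \ref{global}, $H$ is a countable central extension of $\Gamma$. The isomorphism of centers $L^\infty(\widehat{Z'})\to L^\infty(\widehat Z)$ is implemented by a measure class preserving isomorphism $f:\widehat Z\to\widehat{Z'}$, and $f(\chi)=\rho_\chi|_{Z'}$. For almost every $\chi$, Proposition \ref{fiber} gives $\alpha_\chi\in\Aut(\Gamma)$, a map $\xi_\chi:\Gamma\to\T$ and a unitary $w_\chi$ with
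\begin{equation}\label{form}
\rho_\chi(s'(g))=\xi_\chi(g)\,w_\chi u_{\alpha_\chi(g)}w_\chi^*,\quad\text{for all }g\in\Gamma.
\end{equation}
Comparing the cocycles of the two sides, we obtain
\begin{equation}\label{cob}
\xi_\chi(g)\xi_\chi(h)\overline{\xi_\chi(gh)}=f(\chi)(c'(g,h))\cdot\overline{\chi(c(\alpha_\chi(g),\alpha_\chi(h)))}.
\end{equation}
This is \eqref{fcond}.

Conversely, assume that $f$ satisfies \eqref{fcond}. As $\Aut(\Gamma)$ is countable, we can choose $\alpha_\chi$ measurably so that the right side of \eqref{cob} is a coboundary. The coboundary map on $\T^\Gamma$ is a continuous homomorphism of compact metrizable groups, so it has a Borel section on its range. Hence \eqref{cob} has a measurable solution $\xi_\chi$. Put
\[
\rho_\chi(zs'(g))=f(\chi)(z)\,\xi_\chi(g)\,u_{\alpha_\chi(g)},\qquad z\in Z',\ g\in\Gamma.
\]
Then $\rho=\int^\oplus\rho_\chi\,d\nu(\chi)$ is a unitary representation of $H$ in $\cL(G)$. The unitaries $\rho(Z')$ generate the center, and $\rho(H)$ then generates $\cL(G)$. Since $\tau\circ\rho=\tau_{f_*\nu}$ and $f_*\nu$ is equivalent to the Haar measure, $\cL(G)\cong\cM(H,f_*\nu)\cong\cL(H)$.
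\end{proof}

\section{Lattices in simple Lie groups}

From now on, $G<\bG$ is a lattice, $Z=Z(G)$ and $\Gamma=G/Z$. We use the following standard facts.
\begin{enumerate}
\item[(L1)] The subgroup $Z=G\cap Z(\bG)$ has finite index in $Z(\bG)$, and $\Gamma$ is a lattice in the center-free group $\Ad(\bG)$. It is ICC and finitely presented, and it has no nontrivial amenable normal subgroup \cite{Ra72,Ma91}.
\item[(L2)] The groups $G$ and $\Gamma$ have property (T) \cite[Sections 1.7 and 3.5]{BHV08}.
\item[(L3)] Every automorphism of $\Gamma$ extends to a continuous automorphism of $\Ad(\bG)$, and $\Out(\Gamma)$ is finite \cite{Ma91}.
\item[(L4)] The group $\Gamma$ is properly proximal \cite[Proposition 1.6]{BIP21}.
\end{enumerate}
In particular, $H_2(\Gamma)$ is finitely generated, so $H^2(\Gamma,\T)$ is a compact abelian Lie group. Also, $G^{ab}$ and $\Gamma^{ab}$ are finite, so $m_G<\infty$ by \eqref{dual}.

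The remaining input is the stable recovery theorem of \cite{OAI26}. It is stated there for ICC groups commensurable with property (T) lattices over local fields of characteristic zero. We only need the following case.

\begin{thm}[\cite{OAI26}]\label{oai}
Every lattice in a connected, center-free, simple Lie group of real rank at least two is twisted W$^*$-superrigid, in the sense of Definition \ref{defts}.
\end{thm}

Thus Theorem C and Propositions \ref{fiber} and \ref{global} apply to $\Gamma$.

\begin{rem}
Theorem C also covers split extensions. Let $A$ be a countably infinite abelian group and let $\Gamma$ be perfect, for example $\Gamma=\operatorname{SL}_3(\Z)$. If $\cL(A\times\Gamma)\cong\cL(H)$, then $\omega_H$ is trivial by \eqref{fcond}, so $H\cong Z(H)\times\Gamma$ by \eqref{uct}. This extends to lattices the product decomposition of \cite[Theorem A]{CFQT24}.
\end{rem}

We close this section with two classical facts about $\widetilde{\Sp}_{2n}(\Z)$.

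\begin{ex}\label{perfect}
\emph{For $n\geq3$, the group $\widetilde{\Sp}_{2n}(\Z)$ is perfect.} For each root $a$, let $x_a$ be the exponential of the standard root vector in the universal cover of $\Sp_{2n}(\R)$. The images of these elements generate $\Sp_{2n}(\Z)$. For a long root $a$, the element $(x_ax_{-a}^{-1}x_a)^4$ generates $\pi_1(\Sp_{2n}(\R))\cong\Z$. So the $x_a$ generate $\widetilde{\Sp}_{2n}(\Z)$.

The Chevalley commutator relations hold in the cover, because they take place in simply connected unipotent subgroups. When $n\geq3$, each short root belongs to a subsystem of type $A_2$, so the corresponding $x_a$ is a commutator. The relation $[x_{e_1-e_2},x_{2e_2}]=x_{e_1+e_2}^{\pm1}x_{2e_1}^{\pm1}$ and its Weyl conjugates then show that the long root elements also lie in the commutator subgroup.
\end{ex}

\begin{ex}\label{level}
\emph{Let $n\geq2$ and let $G$ be the preimage of the principal congruence subgroup $\Gamma(4)$. Then $Z(G)\cong\Z$ and $m_G\geq2$.} The first assertion holds because $-1\notin\Gamma(4)$. For the second, consider $\theta(\Omega)=\sum_{x\in\Z^n}e^{2\pi i x^t\Omega x}$ on the Siegel upper half space. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma(4)$ one has $\theta(\gamma\Omega)^2=\det(c\Omega+d)\,\theta(\Omega)^2$ \cite[Chapter 1]{AZ95}. Hence $\theta(\gamma\Omega)/\theta(\Omega)$ splits the metaplectic double cover over $\Gamma(4)$. This gives a homomorphism $G\to\Z/2\Z$ which is nontrivial on $Z(G)$, and \eqref{dual} applies.
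\end{ex}

\section{Proof of Theorem B}

Write $O=\Out(\Gamma)$ and $X=H^2(\Gamma,\T)$. Inner automorphisms act trivially on $X$, so $\Aut(\Gamma)$ acts through the finite group $O$.

Let $H$ be a countable central extension of $\Gamma$ with $m_H<\infty$. Denote by $\mathscr C_H$ the finite set of connected components of the closed subgroups $oK_H$, $o\in O$. These are cosets of tori, all of the same dimension, and their union is $OK_H$. For $C\in\mathscr C_H$, let $\lambda_C$ be the translated Haar probability measure on $C$. Put $\lambda_H=\sum_{C\in\mathscr C_H}\lambda_C$.

\begin{lem}\label{components}
With this notation, the following hold.
\begin{enumerate}
\item A Borel set $E\subset\widehat{Z(H)}$ is Haar null if and only if $O\omega_H(E)$ is $\lambda_H$-null.
\item The function $n_H$ is a linear combination of the $1_C$, $C\in\mathscr C_H$, and these are linearly independent in $L^1(\lambda_H)$.
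\item We have $|\omega_H^{-1}(Ox)|=n_H(x)/|\operatorname{Stab}_O(x)|$ for all $x\in X$.
\item If $OK_H=OK_G$, then $\mathscr C_H=\mathscr C_G$, and hence $\lambda_H=\lambda_G$.
\end{enumerate}
\end{lem}

\begin{proof}
If $C,C'$ are cosets of tori and $C\not\subset C'$, then $\lambda_C(C\cap C')=0$. In particular, distinct members of $\mathscr C_H$ meet in a $\lambda_H$-null set. This gives (2). It also shows that the $O$-invariant measure $\lambda_H$ restricts to a multiple of the Haar measure on $K_H$. Since $\omega_H$ is a surjection onto $K_H$ with finite kernel, (1) follows. Part (3) is immediate from \eqref{mult}.

For (4), each $C\in\mathscr C_H$ is covered by the finitely many members of $\mathscr C_G$, so it is contained in one of them. By symmetry the two dimensions agree, and the inclusion is an equality.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem B}]
By Theorem C, it suffices to fix a countable central extension $H$ of $\Gamma$, with center $Z'$, and to show that a map $f$ as in \eqref{fcond} exists if and only if $n_H=n_G$.

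Assume that $f$ exists. We may take it to be a Borel bijection $Y\to Y'$ between conull sets $Y\subset\widehat Z$ and $Y'\subset\widehat{Z'}$, with $O\omega_H(f(\chi))=O\omega_G(\chi)$ for all $\chi\in Y$.

\begin{claim}\label{same}
We have $m_H<\infty$ and $OK_H=OK_G$.
\end{claim}

\begin{proof}[Proof of Claim \ref{same}]
For every $\chi'\in\widehat{Z'}$, the map $f^{-1}$ sends $Y'\cap\chi'\ker\omega_H$ injectively into the finite set $\omega_G^{-1}(O\omega_H(\chi'))$. By Fubini's theorem, for almost every $\chi'$ this intersection is conull in the coset $\chi'\ker\omega_H$. So the compact group $\ker\omega_H$ has a finite conull subset, and it is therefore finite.

The set $Y'$ is dense and $\omega_H(Y')$ lies in the closed set $OK_G$. Hence $K_H\subset OK_G$. Likewise $K_G\subset OK_H$.
\end{proof}

By Lemma \ref{components}(4), $\mathscr C_H=\mathscr C_G$ and $\lambda_H=\lambda_G$. By Lemma \ref{components}(1), the $O$-invariant set
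\[
O\omega_G(\widehat Z\setminus Y)\cup O\omega_H(\widehat{Z'}\setminus Y')
\]
is null. For $x$ outside it, $f$ restricts to a bijection from $\omega_G^{-1}(Ox)$ onto $\omega_H^{-1}(Ox)$. Thus $n_G=n_H$ almost everywhere, by Lemma \ref{components}(3). Then $n_G=n_H$ everywhere, by Lemma \ref{components}(2).

Conversely, assume that $n_H=n_G$. Evaluating at $1$ gives $m_H=m_G<\infty$. Comparing supports gives $OK_H=OK_G$, so $\lambda_H=\lambda_G$. By Lemma \ref{components}(3), the two Borel maps $\widehat Z\to X/O$ and $\widehat{Z'}\to X/O$ have finite fibers of equal size over every point. Fix Borel linear orders on $\widehat Z$ and $\widehat{Z'}$, and let $f$ be the bijection which matches corresponding fibers in increasing order. Then $f$ is Borel and satisfies \eqref{fcond}. It preserves null sets in both directions by Lemma \ref{components}(1).
\end{proof}

\section{Proofs of Theorem A and Corollary D}

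\begin{proof}[\textbf{Proof of Theorem A}]
By Theorem B, $H$ is a central extension of $\Gamma$ with $n_H=n_G$. Write $Z'=Z(H)$. As above,
\begin{equation}\label{data}
m_H=m_G\quad\text{and}\quad\mathscr C_H=\mathscr C_G.
\end{equation}
By \eqref{dual}, $\epsilon_H(H_2(\Gamma))=Z'\cap[H,H]$ has index $m_G$ in $Z'$. So $Z'$ is finitely generated. Since $\Gamma^{ab}$ is finite, $[H,H]$ has finite index in $H$. Part (1) now follows from the next two claims.

\begin{claim}\label{virtual}
The groups $[G,G]$ and $[H,H]$ are isomorphic modulo finite central subgroups.
\end{claim}

\begin{proof}[Proof of Claim \ref{virtual}]
By \eqref{data}, the identity component of $K_H$ is the identity component of some $oK_G$. After changing the identification $H/Z'\cong\Gamma$, we may assume that $K_H$ and $K_G$ have the same identity component $K^0$.

By \eqref{dual}, the maps $H_2(\Gamma)\to Z\otimes\mathbb Q$ and $H_2(\Gamma)\to Z'\otimes\mathbb Q$ induced by $\epsilon_G$ and $\epsilon_H$ both have kernel $(K^0)^\perp$, and their ranges span. So we can identify $Z\otimes\mathbb Q=Z'\otimes\mathbb Q=:V$ in such a way that the two maps agree. Since $\Ext(\Gamma^{ab},V)=0$, the sequence \eqref{uct} shows that pushing $G$ and $H$ out along $Z\to V$ and $Z'\to V$ produces the same central extension $E$ of $\Gamma$.

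The homomorphisms $G\to E$ and $H\to E$ have finite central kernels. Each image generates $E$ together with the central subgroup $V$. Hence both $[G,G]$ and $[H,H]$ map onto $[E,E]$.
\end{proof}

\begin{claim}\label{finitely}
There are finitely many possibilities for $H$.
\end{claim}

\begin{proof}[Proof of Claim \ref{finitely}]
The group $K_H$ is a union of members of $\mathscr C_G$, so it has finitely many possibilities. Given $K_H$, the map $\epsilon_H$ presents $Z'$ as an abelian extension of a group of order $m_G$ by the finitely generated group $H_2(\Gamma)/K_H^\perp$. This leaves finitely many pairs $(Z',\epsilon_H)$ up to isomorphism. For each pair, \eqref{uct} determines the extension class up to the finite group $\Ext(\Gamma^{ab},Z')$.
\end{proof}

For part (2), assume that $\bG$ is simply connected and $G$ is perfect. By (L3), every $\alpha\in\Aut(\Gamma)$ is induced by an automorphism of $\bG$. This automorphism preserves the preimage $GZ(\bG)$ of $\Gamma$, and hence its commutator subgroup, which is $G$. So $\alpha$ lifts to some $\widetilde\alpha\in\Aut(G)$. It follows that $K_G$ is $O$-invariant.

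Since $m_G=1$, we get $n_H=n_G=|O|\,1_{K_G}$. Thus $m_H=1$ and $K_H=K_G$. By \eqref{dual}, $\epsilon_G$ and $\epsilon_H$ are surjective and have the same kernel. As $\Gamma$ is perfect, the term $\Ext$ in \eqref{uct} vanishes. Therefore $H\cong G$.

It remains to describe $\Theta$. Identify $H$ with $G$ and choose representatives $\alpha_1,\dots,\alpha_r$ for $\Out(\Gamma)$. In \eqref{form} we may absorb an inner automorphism into $w_\chi$, so that $\alpha_\chi=\alpha_i$ for some $i=i(\chi)$. The representations $\rho_\chi$ and $\Ad(w_\chi)\circ\pi_\chi\circ\widetilde\alpha_i$ then differ by a character of $G$. As $G$ is perfect, they are equal.

For each $i$, consider the decomposable representation $\zeta\mapsto\Theta(v_h)\,\zeta\,u_{\widetilde\alpha_i(h)}^*$ of $G$ on $\ell^2G$. Its space of invariant vectors is the direct integral of the spaces of invariant vectors in the fibers. By Lemma \ref{line}, the latter space is $\C w_\chi$ if $i(\chi)=i$, and is zero otherwise. Hence $\{\chi:i(\chi)=i\}$ is measurable; let $p_i$ be its characteristic function. Choose a measurable unit vector in each line $\C w_\chi$. These vectors are unitaries, and their direct integral $w$ satisfies the required formula with $\delta_i=\widetilde\alpha_i$.

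The last assertion of the theorem follows from Example \ref{perfect}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary D}]
Let $\Phi:C^*_r(H)\to C^*_r(G)$ be a $\ast$-isomorphism. Every tracial state on a reduced group C$^*$-algebra vanishes on the group elements outside the amenable radical \cite[Theorem 4.1]{BKKO17}. By (L1), the amenable radical of $G$ is $Z$. So $\Phi$ carries the canonical trace of $C_r^*(H)$ to $\tau_\nu$, for some probability measure $\nu$ on $\widehat Z$. Then $\cL(H)\cong\cM(G,\nu)$, and Proposition \ref{global} shows that $H$ is a countable central extension of $\Gamma$. We use the notation $Z'$, $s'$, $c'$ from Section 4.

The centers of the two C$^*$-algebras are $C(\widehat{Z'})$ and $C(\widehat Z)$. So $\Phi$ induces a homeomorphism $f:\widehat Z\to\widehat{Z'}$. Each $\pi_\chi$ extends to $C^*_r(G)$, since $\tau_\chi$ is the composition of $\chi$ with the conditional expectation onto $C^*_r(Z)$. Put
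\[
\rho_\chi(h)=\pi_\chi(\Phi(v_h)),\qquad h\in H.
\]
This representation generates $\cM_\chi$ and restricts to $f(\chi)$ on $Z'$. By \cite[Theorem 4.1]{BKKO17} applied to $H$, its trace vanishes outside $Z'$. Thus Proposition \ref{fiber} applies, and \eqref{form} and \eqref{cob} hold for \emph{every} $\chi$.

In particular, $f$ restricts to a bijection from $\omega_G^{-1}(Ox)$ onto $\omega_H^{-1}(Ox)$ for every $x\in X$. Hence $m_H<\infty$ and $n_H=n_G$. By Theorem B, $\cL(H)\cong\cL(G)$. If $G$ is as in Theorem A(2), we conclude that $H\cong G$.

Now assume that $Z$ is torsion free, so that $\widehat Z$ is connected.

\begin{claim}\label{continuous}
Equation \eqref{cob} holds with $\alpha_\chi=\alpha$ independent of $\chi$, and with $\chi\mapsto\xi_\chi(g)$ continuous for every $g\in\Gamma$.
\end{claim}

\begin{proof}[Proof of Claim \ref{continuous}]
Identify every $L^2(\cM_\chi)$ with $\ell^2\Gamma$. For $\alpha\in\Aut(\Gamma)$, define
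\[
\Pi_\chi^\alpha(g)\zeta=\rho_\chi(s'(g))\,\zeta\,u_{\alpha(g)}^*,
\]
with products taken in $\cM_\chi$. This is a projective representation of $\Gamma$. Its cocycle is the right side of \eqref{cob}, with $\alpha$ in place of $\alpha_\chi$. The map $\chi\mapsto\pi_\chi(a)$ is strongly continuous for $a\in\C G$, and so for all $a\in C^*_r(G)$ by norm approximation. Hence $\chi\mapsto\Pi^\alpha_\chi(g)$ is strongly continuous.

Conjugation by $\Pi^\alpha_\chi$ is a genuine unitary representation $\sigma^\alpha_\chi$ of $\Gamma$ on the Hilbert--Schmidt operators. Let $P^\alpha_\chi$ be the projection onto its invariant vectors. By property (T), there are a finitely supported probability measure $\kappa$ on $\Gamma$ and $t<1$ such that
\[
\|\sigma^\alpha_\chi(\kappa)^n-P^\alpha_\chi\|\leq t^n,\quad\text{for all }\chi\text{ and }n\geq1.
\]
Therefore $\chi\mapsto P^\alpha_\chi$ is strongly continuous.

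By \eqref{form} and Lemma \ref{line}, $P^\alpha_\chi\neq0$ if and only if $\alpha=\alpha_\chi$ in $\Out(\Gamma)$. In that case its range is spanned by the projection $q_\chi$ onto the unique $\Pi^\alpha_\chi$-invariant line. The sets $\{\chi:P^\alpha_\chi\neq0\}$ are open, and they partition $\widehat Z$ as $\alpha$ runs over representatives of $\Out(\Gamma)$. By connectedness, one of them is all of $\widehat Z$. Fix the corresponding $\alpha$.

For any $\chi_0$, the operator $P^\alpha_\chi(q_{\chi_0})=\operatorname{Tr}(q_\chi q_{\chi_0})\,q_\chi$ depends continuously on $\chi$ and is nonzero near $\chi_0$. Normalizing it shows that $\chi\mapsto q_\chi$ is continuous in the Hilbert--Schmidt norm. So the eigenvalue $\xi_\chi(g):=\operatorname{Tr}(\Pi^\alpha_\chi(g)q_\chi)\in\T$ is continuous in $\chi$. It satisfies \eqref{cob}, because it describes the restriction of $\Pi^\alpha_\chi$ to an invariant line.
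\end{proof}

A continuous map from a compact connected abelian group to $\T$ is homotopic to a unique character; this is the fact underlying \cite{Sc74}. It gives a homomorphism $\deg:C(\widehat Z,\T)\to Z$ which is the identity on $Z$. Since $f$ is a homeomorphism, $\widehat{Z'}$ is connected as well, and $\beta(z)=\deg(z\circ f)$ defines an isomorphism $\beta:Z'\to Z$.

Put $b(g)=\deg(\chi\mapsto\xi_\chi(g))$. Applying $\deg$ to \eqref{cob}, we get
\[
b(g)b(h)b(gh)^{-1}=\beta(c'(g,h))\,c(\alpha(g),\alpha(h))^{-1}.
\]
Therefore $zs'(g)\mapsto\beta(z)b(g)s(\alpha(g))$ is an isomorphism from $H$ onto $G$.

Finally, let $G$ be the group from Example \ref{level}. Its center is torsion free, so it is C$^*$-superrigid. By \eqref{uct}, there is a central extension $G_1$ of $\Gamma$ by $\epsilon_G(H_2(\Gamma))$ with $\epsilon_{G_1}=\epsilon_G$. Put $H=G_1\times\Z/m_G\Z$. Then $K_H=K_G$ and $m_H=m_G$, so $\cL(H)\cong\cL(G)$ by Theorem B. Since $m_G\geq2$, the center of $H$ has torsion, and thus $H\not\cong G$.
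\end{proof}

\end{document}
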